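\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\g}{\mathfrak g}
\newcommand{\ii}{\boldsymbol i}
\newcommand{\jj}{\boldsymbol j}
\newcommand{\im}{\sqrt{-1}}
\newcommand{\ff}{\mathsf f}
\newcommand{\ee}{\mathsf e}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Coind}{\operatorname{Coind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ch}{\operatorname{ch}}
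\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\gmod}{\text{-gmod}}

\title{A categorification of the monodromy of the Casimir connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\begin{center}
We categorify the monodromy of the Casimir connection of any symmetrizable
Kac--Moody algebra around all root hyperplanes, real and imaginary.
\end{center}
\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

In this paper we lift the monodromy of the Casimir connection of a symmetrizable
Kac--Moody algebra $\g$ to a group action on derived categories of cyclotomic
Khovanov--Lauda--Rouquier algebras. The Cartan datum and the ground field are
arbitrary.

In~\cite{KL3} Khovanov and Lauda attach a 2-category to any root datum, prove
that it categorifies the idempotented quantum group for $\mathfrak{sl}_n$, and
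predict that it acts on modules over the cyclotomic quotients $R^\Lambda(\beta)$
of the rings introduced in~\cite{KL1,KL2,Rou}. By theorems of
Kang--Kashiwara~\cite{KK} and Webster~\cite{Web1}, these quotients categorify the
weight spaces
\[
V=V(\Lambda)_{\Lambda-\beta}
\]
of the integrable highest weight modules. In all of this work the quantum
parameter $q$ is a shift of grading.

The parameter $q$ has an older life as the exponential of a coupling constant in
a differential equation. Let $I$ be the set of simple roots, and let $\X_\beta$
be the complement in $\C^I$ of the hyperplanes $\ker\alpha$, over all roots
$0<\alpha\le\beta$. The Casimir connection is the flat connection
\begin{equation}\label{eq-casimir}
\nabla_\hbar=d-\hbar\sum_{0<\alpha\le\beta}K_\alpha\,\frac{d\alpha}{\alpha},
\qquad K_\alpha=\sum_b f_\alpha^{\,b}e_\alpha^{\,b},
\end{equation}
on the trivial bundle over $\X_\beta$ with fibre $V$, see~\cite{FMTV,ATL}. Here
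$e_\alpha^{\,b}$ and $f_\alpha^{\,b}$ are dual bases of $\g_\alpha$ and
$\g_{-\alpha}$. Several earlier results suggest that the two meanings of $q$
should be linked.
\begin{enumerate}
\item For formal $\hbar$, the monodromy of $\nabla_\hbar$ inside the complexified
Tits cone is given by Lusztig's braid group operators. This is due to Toledano
Laredo~\cite{TL} in finite type and to Appel and Toledano Laredo~\cite{ATL} in
general.
\item These operators lift to the derived equivalences of Chuang and
Rouquier~\cite{CR}, for which Cautis and Kamnitzer~\cite{CK} proved braid
relations in simply-laced type. Munasinghe and Webster~\cite{MW} obtain derived
equivalences across real root walls between the steadied quotients
of~\cite{Web2}.
\item For symmetric Cartan data in characteristic zero, quantized quiver
varieties carry wall-crossing functors~\cite{BPW,BL}. The program of
Bezrukavnikov and Okounkov relates derived equivalences of quiver varieties to
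the monodromy of a trigonometric Casimir connection, see~\cite[Section~1.1]{MO}.
\end{enumerate}
The first two items involve real roots only, since imaginary root hyperplanes do
not meet the interior of the Tits cone. The connection \eqref{eq-casimir} has
poles along these hyperplanes as well. We treat all roots at once, and we compare
functors with flat sections directly, by an integral formula.

\vspace{0.1in}

In Section~\ref{sec-wall} we adjoin one strand of a new color to the diagrams
of~\cite{KL1,KL2} and obtain a graded algebra $A$. To each chamber $C$ of the
real arrangement underlying $\X_\beta$ we assign a triangulated category $\D_C$
of complexes of $A$-modules. The inclusion of $\D_C$ has a left adjoint $W_C$.
We write $C_+$ for the chamber containing the positive orthant. For chambers
$C,C'$ let $p_{C'C}$ be the homotopy class of the broken line
\[
\theta\;\longrightarrow\;-\im\,\theta'\;\longrightarrow\;\theta',
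\qquad \theta\in C,\quad\theta'\in C'.
\]
When the chambers are adjacent, this is the positive half-turn around their
common wall.

In Section~\ref{sec-periods} we assign to each object $M$ of $\D_C$ a holomorphic
function
\[
\Psi_M\colon C+\im\,\R^I\longrightarrow V,
\]
which we call its \emph{period}. It is an integral over the horizontal positions
of the strands, in which each order of the strands is weighted by its graded
multiplicity in $M$, evaluated at
\[
q=e^{\pi\im\,\hbar}.
\]
Periods are defined for \emph{nonresonant} $\hbar\in\C$. This excludes only the
nonzero rational numbers with denominator at most $d$, where $d=d(\Lambda,\beta)$
is given in \eqref{eq-d}. We write $\C_q$ for $\C$ regarded as a
$\Z[q,q^{-1}]$-module through this value of $q$.

We prove three theorems. Each holds for any Cartan datum, dominant integral
weight $\Lambda$, element $\beta\in\N[I]$ and field $\Bbbk$.

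\begin{thm}\label{thm-action}
The category $\D_{C_+}$ is equivalent to the bounded derived category of
finite-dimensional graded $R^\Lambda(\beta)$-modules. The functors
$W_{C'}\colon\D_C\to\D_{C'}$ are equivalences. Sending $p_{C'C}$ to $W_{C'}$, for
adjacent chambers, defines an action of the fundamental groupoid of $\X_\beta$,
up to isomorphisms of functors.
\end{thm}

\begin{thm}\label{thm-periods}
For nonresonant $\hbar$, every period is a flat section of $\nabla_\hbar$. The
map $[M]\mapsto\Psi_M$ is an isomorphism from $K_0(\D_{C_+})\otimes\C_q$ onto the
space of flat sections over $C_+$.
\end{thm}

\begin{thm}\label{thm-continuation}
For nonresonant $\hbar$ and $M\in\D_C$, the analytic continuation of $\Psi_M$
along $p_{C'C}$ is the period of $W_{C'}M$.
\end{thm}

Combining them, we obtain a categorified Kohno--Drinfeld theorem.

\begin{thm}\label{thm-main}
The group $\pi_1(\X_\beta)$ acts on $D^b(R^\Lambda(\beta)\gmod)$ by
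autoequivalences that commute with the grading shift. For every nonresonant
$\hbar$, in particular for every $\hbar\notin\Q$, the period map identifies the
induced action on the Grothendieck group at $q=e^{\pi\im\,\hbar}$ with the
monodromy representation of the Casimir connection on
$V(\Lambda)_{\Lambda-\beta}$.
\end{thm}

By~\cite{BK}, the theorem applies to the blocks of symmetric groups in
characteristic $p$, where $V(\Lambda)$ is the basic representation of
$\widehat{\mathfrak{sl}}_p$. It also has consequences for the connection itself.

\begin{cor}\label{cor-unitary}
For nonresonant $\hbar$, the monodromy of $\nabla_\hbar$ is a specialization of a
representation over $\Z[q,q^{-1}]$. For small real $\hbar$ it preserves a
positive definite Hermitian form.
\end{cor}

\vspace{0.1in}

Theorem~\ref{thm-action} is proved in Section~\ref{sec-wall}. Induction in one
order is coinduction in the other, and this turns wall-crossing into a mutation
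of semiorthogonal decompositions, as happens for window shifts in~\cite{HLS}.
Theorems~\ref{thm-periods} and~\ref{thm-continuation} are proved in
Section~\ref{sec-periods}, after the analytic preparations of
Section~\ref{sec-integrals}. The integrands are those of
Schechtman--Varchenko~\cite{SV} and Felder--Markov--Tarasov--Varchenko~\cite{FMTV}.
The idea of studying the Casimir connection by Fourier transform appears in the
work of Finkelberg, Kapranov and Schechtman~\cite{FS,FKS}. Our point is that the
character of an induced module gives the boundary value of a holomorphic function
of the positions of the strands. Its Fourier transform therefore vanishes on a
half-space, and this half-space consists of chambers whose functors $W_C$ kill
the module.

We do not compare $W_C$ with Rickard complexes at real walls, and we do not prove
that the action is coherent. We leave open whether the action is faithful.

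\section{Rings $R(\nu)$ with a framing strand}

\subsection{Notation}

Let $(I,\cdot)$ be a Cartan datum and $\g$ the complex Kac--Moody algebra
attached to it. We regard positive roots as elements of $\N[I]$, and we take the
invariant form on $\g$ that induces $i\cdot j$ on simple roots. The Chevalley
generators are scaled so that $(e_i,f_i)=1$. Then $[e_i,f_i]$ acts on a vector of
weight $\mu$ by $(\mu,i)=\frac{i\cdot i}{2}\langle i,\mu\rangle$. The
contravariant form identifies $V$ with $V^*$, and the operators $K_\alpha$ are
self-adjoint for it. We put $K_\alpha=0$ if $\alpha\in\N[I]$ is not a root.

Fix $\Lambda$ and $\beta\ne0$, and let $n$ be the height of $\beta$. Extend the
Cartan datum by a vertex $\infty$ with
\[
\infty\cdot\infty=2,\qquad \infty\cdot i=-(\Lambda,i),
\]
and put $\nu=\infty+\beta$. Letters in $I$ will be called \emph{black}. Fix a
coloring $c$ of $\{0,1,\dots,n\}$ with $c(0)=\infty$ and $\sum_kc(k)=\nu$, and
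let
\begin{equation}\label{eq-d}
d=\sum_{0\le k\le l\le n}|c(k)\cdot c(l)|.
\end{equation}

\subsection{Recollections}\label{subsec-recall}

Let $R(\nu)$ be the graded $\Bbbk$-algebra of~\cite{KL1,KL2,Rou} for the extended
datum, generated by idempotents $e(\ii)$, dots $x_k$ and crossings $\psi_k$. For
black $i,j$ the polynomials $Q_{ij}$ may be those of~\cite{KL2} or any others
allowed in~\cite{KK}. For the new vertex we use the relations of~\cite{KL2}, so
that $Q_{i\infty}(u,0)=u^{\langle i,\Lambda\rangle}$.

For $\gamma+\delta=\nu$ there are exact functors $\Ind_{\gamma,\delta}$ and
$\Coind_{\gamma,\delta}$, left and right adjoint to the restriction
$\Res_{\gamma,\delta}$ from $R(\nu)$ to $R(\gamma)\otimes R(\delta)$. The
character of a finite-dimensional graded module is
$\ch M=\sum_{\ii}\operatorname{gdim}(e(\ii)M)\,\ii$. We use the following known
facts.
\begin{enumerate}
\item[(K1)] $R(\nu)e(\ii)$ is free over the polynomials in the dots, with a basis
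$\psi_w e(\ii)$ indexed by permutations. The character of
$\Ind_{\gamma,\delta}X$ is obtained from that of $X$ by replacing each pair of
words with the sum of its shuffles, where moving $i$ past $j$ contributes
$q^{-i\cdot j}$.
\item[(K2)] Characters satisfy the quantum Serre relations. In particular, for
$\gamma\in\N[I]$ the character of an $R(\gamma)$-module at $q=1$ is a linear
functional on $U(\mathfrak n^+)_\gamma$.
\item[(K3)] Over $\Q(q)$, every character is a linear combination of iterated
quantum shuffles of single letters.
\item[(K4)] $R^\Lambda(\beta)$ is finite-dimensional, and the Grothendieck group
of its graded projective modules is the weight space $\Lambda-\beta$ in the
integral form of the quantum deformation of $V(\Lambda)$.
\end{enumerate}
The first three are in~\cite{KL1,KL2}. For (K3), recall that a character vanishes
on the radical of Lusztig's form, and that the rows of the Gram matrix of this
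form on words are multiples of iterated shuffles. The fourth is in~\cite{KK}. It
shows that $R^\Lambda(\beta)$ has $\dim V$ graded simple modules up to shift.
Their characters stay linearly independent at any $q\in\C^\times$ for which
$[k]_i\neq0$ whenever $1\le k\le\beta_i$, since the classes of the projectives
$R^\Lambda(\beta)e(\ii)$ then span. By \eqref{eq-d} this condition holds for
nonresonant $\hbar$.

The next lemma is due to Lauda and Vazirani~\cite[Theorem~2.2]{LV}. We recall the
argument to make clear that the isomorphism is functorial.

\begin{lem}\label{lem-coind}
Up to a grading shift, $\Coind_{\gamma,\delta}$ is isomorphic to
$\Ind_{\delta,\gamma}$ composed with the flip of tensor factors.
\end{lem}

\begin{proof}
Let $e_{\gamma,\delta}\in R(\nu)$ be the unit of $R(\gamma)\otimes R(\delta)$,
and let $w$ be the permutation that exchanges the two blocks. The top quotient of
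the Mackey filtration of $e_{\gamma,\delta}R(\nu)e_{\delta,\gamma}$ is free of
rank one on $\psi_w$ and is the flip bimodule. Multiplication followed by
projection to this quotient pairs $e_{\gamma,\delta}R(\nu)$ with
$R(\nu)e_{\delta,\gamma}$. These modules are free on elements $\psi_x$ and
$\psi_y$ indexed by shortest coset representatives. The pairing of $\psi_x$ with
$\psi_y$ is $0$ if $\ell(x)+\ell(y)<\ell(w)$, and is $\delta_{xy,w}$ if equality
holds. The map $y\mapsto wy^{-1}$ is a bijection between the index sets, with
$\ell(wy^{-1})=\ell(w)-\ell(y)$. So the pairing is unitriangular, and it
identifies $R(\nu)e_{\delta,\gamma}$ with the bimodule dual to
$e_{\gamma,\delta}R(\nu)$.
\end{proof}

\subsection{The algebra $A$}

The dot $z$ on the $\infty$-strand is central in $R(\nu)$. Put
\[
A=R(\nu)/(z).
\]
This is Webster's algebra with one red strand~\cite{Web1}. The functors above
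preserve the property of being killed by $z$, and from now on all modules have
this property.

Let $e$ be the sum of the $e(\ii)$ over words beginning with $\infty$. By (K1),
$eAe=R(\beta)$, and the ideal $eA(1-e)Ae$ is generated by the diagrams in which
the $\infty$-strand crosses the first $k\ge1$ black strands and returns. Such a
diagram equals $\prod_{m\le k}x_m^{\langle i_m,\Lambda\rangle}e(\ii)$ in
$R(\beta)$. Hence
\[
B:=A/A(1-e)A\;\cong\;R^\Lambda(\beta).
\]

\section{Wall-crossing functors}\label{sec-wall}

\subsection{The categories $\D_C$}

Let $\D$ be the full subcategory of the bounded derived category of graded
$A$-modules formed by complexes with finite-dimensional cohomology. A \emph{word
of} $M\in\D$ is a sequence $\ii$ with $e(\ii)H^*(M)\ne0$. We put
$\ch M=\sum_m(-1)^m\ch H^m(M)$.

View $\theta\in\R^I$ as a linear function on $\Z[I]$, and extend it to $\infty$
by requiring $\theta(\nu)=0$. The value of $\theta$ on a word is its value on the
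sum of the letters. A prefix is \emph{proper} if it is neither empty nor the
whole word.

\begin{defn}
$\D_\theta\subset\D$ is the full subcategory of those $M$ for which $\theta\le0$
on every prefix of every word of $M$.
\end{defn}

This is a triangulated subcategory. Its modules are the finite-dimensional
modules over a steadied quotient in the sense of~\cite{Web2}. The following lemma
is a form of the fact that cuspidal modules have roots as their
weights~\cite{TW}.

\begin{lem}\label{lem-chamber}
Let $\theta$ lie in a chamber $C$. If $M\in\D_\theta$, then $\theta<0$ on every
proper prefix of every word of $M$. The category $\D_\theta$ depends only on $C$.
\end{lem}

\begin{proof}
If the first claim fails, then $\theta$ vanishes on a nonempty black prefix or
black suffix of a word of $M$. Choose a shortest one, and let $\gamma\le\beta$ be
its weight. Restricting $H^*(M)$ to these strands gives a nonzero
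$R(\gamma)$-module such that $\theta<0$ on all proper prefixes of its words. By
(K2) its character at $q=1$ is a nonzero functional on $U(\mathfrak n^+)_\gamma$.

Since $\theta(\gamma)=0$, the weight $\gamma$ is not a root. Order the roots by
decreasing value of $\theta$. Every PBW monomial of weight $\gamma$ has at least
two factors, and $\theta\ge0$ on the first. So the functional kills all PBW
monomials, a contradiction.

It follows that for fixed $M$ the set $\{\theta\in C:M\in\D_\theta\}$ is both open
and closed in $C$.
\end{proof}

We write $\D_C$ for this category.

\subsection{The dominant chamber}

An object lies in $\D_{C_+}$ exactly when all its words begin with $\infty$, that
is, when its cohomology consists of $B$-modules.

\begin{prop}\label{prop-dominant}
The functor $D^b(B\gmod)\to\D_{C_+}$ is an equivalence.
\end{prop}

\begin{proof}
Let $\mathcal J$ be the triangulated subcategory generated by the modules
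$\Ind_{i,\nu-i}X$, with $i\in I$ and $X$ possibly infinite-dimensional. By
adjunction there are no morphisms from $\mathcal J$ to shifts of $B$-modules. We
claim that the kernel of $Ae(\infty\ii)\to Be(\infty\ii)$ lies in $\mathcal J$.
The argument is a variant of the exact sequence of Kang and Kashiwara~\cite{KK}.

Use induction on the length of $\ii$, the empty word being trivial. Write
$\ii=\ii'i$, let $N=R^\Lambda(\beta-i)e(\ii')$, and put
\[
Y=\Ind_{\nu-i,i}(N\otimes R(i)),\qquad X=\Res_{i,\nu-i}Y.
\]
By the induction hypothesis and transitivity of induction, the kernel of
$Ae(\infty\ii)\to Y$ lies in $\mathcal J$. The words of $Y$ begin with $\infty$
or with $i$, so the counit $\Ind_{i,\nu-i}X\to Y$ has cokernel
$B\otimes_AY=Be(\infty\ii)$.

Let $p$ be the sum of all dots of color $i$, a central element. The module $Y$ is
a direct sum of $n+1$ free $\Bbbk[p]$-modules of rank $\dim N$, one for each
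shuffle, and $X$ is one of these summands. Thus the counit is a map between free
$\Bbbk[p]$-modules of the same rank $(n+1)\dim N$. Its cokernel is
finite-dimensional, so it is injective. This proves the claim.

The claim gives $\Ext^{>0}_A(P,N')=0$ for every projective $B$-module $P$ and
every $B$-module $N'$. Projective resolutions over $B$ therefore compute
$\Ext_A$ between $B$-modules, and the functor is fully faithful. It is
essentially surjective because $B$-modules generate $\D_{C_+}$.
\end{proof}

\subsection{Truncation}

Call $\theta\in\R^I$ \emph{generic} if its coordinates are linearly independent
over $\Q$. Say that $\theta$ is \emph{near} $\xi$ if $\theta(\gamma)$ has the sign
of $\xi(\gamma)$ whenever $0\le\gamma\le\nu$ and $\xi(\gamma)\ne0$.

\begin{lem}\label{lem-truncation}
Let $\theta$ be generic. Every $M\in\D$ fits into distinguished triangles
\[
E\longrightarrow M\longrightarrow M',\qquad
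M''\longrightarrow M\longrightarrow E',
\]
with $M',M''\in\D_\theta$. Here $E$ is an iterated extension of objects
$\Ind_{\gamma,\delta}X$, and $E'$ of objects $\Coind_{\gamma,\delta}X$, all with
$\theta(\gamma)>0$. If $\theta$ is near $\xi$ and $M\in\D_\xi$, then all these
objects lie in $\D_\xi$ and have $\xi(\gamma)=0$.
\end{lem}

\begin{proof}
Let $h(M)$ be the largest value of $\theta$ on a prefix of a word of $M\neq0$. It
lies in a fixed finite set. If $h(M)=0$, then $M\in\D_\theta$. Otherwise, by
genericity, the maximum is attained at a single weight $\gamma$. Put
$\delta=\nu-\gamma$ and $X=\Res_{\gamma,\delta}M$.

Let $(\ii,\jj)$ be a word of $X$. Then $\theta<h(M)$ on every prefix of $\ii$
other than $\ii$, and $\theta<0$ on every nonempty prefix of $\jj$. So
$\theta\le h(M)$ on the prefixes of all shuffles of $\ii$ and $\jj$, and only the
trivial shuffle has a prefix of weight $\gamma$. It follows that the cohomology
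of $\Res_{\gamma,\delta}\Ind_{\gamma,\delta}X$ has the same dimension as that of
$X$. The counit $\Ind_{\gamma,\delta}X\to M$ becomes a split epimorphism after
applying $\Res_{\gamma,\delta}$, hence an isomorphism. Its cone is therefore zero
or has a smaller value of $h$. Repeating this step gives the first triangle.

By Lemma~\ref{lem-coind}, the same count applies to $\Coind_{\gamma,\delta}X$.
Taking fibres of the units $M\to\Coind_{\gamma,\delta}X$ gives the second
triangle.

Suppose that $\theta$ is near $\xi$ and $M\in\D_\xi$. Then $\theta(\gamma)>0$ and
$\xi(\gamma)\le0$ force $\xi(\gamma)=0$. So $\xi\le0$ on the prefixes of $\ii$, of
$\jj$, and of their shuffles, and each step stays in $\D_\xi$.
\end{proof}

If $\theta(\gamma)>0$, then $\Res_{\gamma,\delta}$ kills $\D_\theta$, so
\begin{equation}\label{eq-orth}
\Hom(\Ind_{\gamma,\delta}X,\D_\theta)=0
=\Hom(\D_\theta,\Coind_{\gamma,\delta}X).
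\end{equation}
Thus, for generic $\theta\in C$, the assignment $M\mapsto M'$ is a left adjoint
\[
W_C\colon\D\longrightarrow\D_C
\]
to the inclusion. It is an exact functor that commutes with the grading shift. By
Lemma~\ref{lem-chamber} it depends only on $C$.

\subsection{The action of the fundamental groupoid}

\begin{prop}\label{prop-adjacent}
Let $C$ and $C'$ be adjacent chambers, separated by a hyperplane $H$. Then
$W_{C'}\colon\D_C\to\D_{C'}$ is an equivalence. If a chamber $C''$ is on the same
side of $H$ as $C'$, then $W_{C''}W_{C'}\cong W_{C''}$ on $\D_C$.
\end{prop}

\begin{proof}
Take a general point $\xi$ of the common wall, and generic points $\theta\in C$
and $\theta'\in C'$ near $\xi$. Both $\D_C$ and $\D_{C'}$ lie in $\D_\xi$. If
$0<\gamma<\nu$ and $\xi(\gamma)=0$, then evaluation at $\gamma$ is an equation of
$H$, so $\theta(\gamma)$ and $\theta'(\gamma)$ have opposite signs.

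Let $\mathcal I$ be the triangulated subcategory generated by those objects
$\Ind_{\gamma,\delta}X$ of $\D_\xi$ for which $\xi(\gamma)=0$ and
$\theta'(\gamma)>0$. By Lemma~\ref{lem-coind} its generators are also exactly the
objects $\Coind_{\delta,\gamma}X$ of $\D_\xi$ for which $\xi(\delta)=0$ and
$\theta(\delta)>0$. Hence \eqref{eq-orth} gives
\[
\Hom(\mathcal I,\D_{C'})=0=\Hom(\D_C,\mathcal I).
\]
Apply Lemma~\ref{lem-truncation}, using the first triangle for $\theta'$ and the
second for $\theta$. It shows that $\D_{C'}$ and $\D_C$ are the right and left
semiorthogonal complements of $\mathcal I$ in $\D_\xi$. Each of them is therefore
mapped equivalently onto $\D_\xi/\mathcal I$. Since $M\to W_{C'}M$ is invertible
in this quotient, $W_{C'}$ is the resulting equivalence $\D_C\to\D_{C'}$.

Finally, \eqref{eq-orth} gives $\Hom(\mathcal I,\D_{C''})=0$. So $W_{C''}$ kills
$\mathcal I$ and inverts the natural map $M\to W_{C'}M$ for $M\in\D_C$.
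\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-action}]
The first assertion is Proposition~\ref{prop-dominant}. Let $C_0,\dots,C_m$ be a
minimal gallery, so that it crosses no hyperplane twice.
Proposition~\ref{prop-adjacent} and induction on $m$ give
\[
W_{C_m}\cdots W_{C_2}W_{C_1}\cong W_{C_m}W_{C_1}\cong W_{C_m}
\qquad\text{on }\D_{C_0}.
\]
So $W_{C_m}\colon\D_{C_0}\to\D_{C_m}$ is an equivalence, and the composite does
not depend on the gallery. By Salvetti's theorem~\cite{Sal}, see also~\cite{Par},
the fundamental groupoid of a complexified real arrangement is generated by the
positive half-turns, subject only to the relations that identify minimal
galleries with the same ends.
\end{proof}

\section{Integrals over positions of strands}\label{sec-integrals}

The integrals that we need diverge at the exponents prescribed by the Cartan
datum. In this section we distinguish all the strands and make the exponents
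independent variables $a_{kl}=a_{lk}$, for $0\le k<l\le n$. We later specialize to
\[
a(\hbar)_{kl}=\hbar\;c(k)\cdot c(l).
\]
Sections~\ref{subsec-universal} and~\ref{subsec-rational} contain versions of
identities from~\cite{SV,FMTV}, with short proofs.

\subsection{A universal connection}\label{subsec-universal}

Let $[n]=\{1,\dots,n\}$. For an ordering $\sigma=\sigma_1\dots\sigma_r$ of a
subset of $[n]$, define elements of the free algebra on $\ff_1,\dots,\ff_n$ by
\[
\ff_\sigma=\ff_{\sigma_r}\cdots\ff_{\sigma_1},\qquad
[\ff]_\sigma=[\ff_{\sigma_r},[\dots,[\ff_{\sigma_2},\ff_{\sigma_1}]\dots]].
\]
Let $F$ be the span of the $\ff_\sigma$ over all orderings of $[n]$. For a letter
$k$ of $\sigma$ put
\[
m_k(\sigma)=a_{0k}+\sum_{l\text{ precedes }k}a_{lk},\qquad
\ee_k\ff_\sigma=m_k(\sigma)\,\ff_{\sigma\setminus k}.
\]
Define a bilinear form on $F$, and an operator for each nonempty $T\subset[n]$, by
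\[
(\ff_\sigma,y)_a=\ee_{\sigma_1}\cdots\ee_{\sigma_n}y,\qquad
K_T\ff_\sigma=m_{\tau_1}(\sigma)\,[\ff]_\tau\,\ff_{\sigma\setminus T},
\]
where $\tau$ is the ordering of $T$ induced by $\sigma$. Let $\pi\colon F\to V$
be the surjection sending $\ff_\sigma$ to
$f_{c(\sigma_n)}\cdots f_{c(\sigma_1)}v_\Lambda$. Write $c(T)=\sum_{k\in T}c(k)$,
and let $G$ be the group of color-preserving permutations of $[n]$.

\begin{lem}\label{lem-universal}
The operators $K_T$ are self-adjoint for $(\,,)_a$. If $a=a(\hbar)$, then
\[
\pi\sum_{c(T)=\alpha}K_T=-\hbar K_\alpha\pi\qquad\text{for all }\alpha,
\]
and $(y,F)_a=0$ for every $G$-invariant $y\in\ker\pi$.
\end{lem}

\begin{proof}
Consider the contragredient Lie algebra of any symmetric complex matrix, with its
invariant form~\cite[Theorem~2.2]{Kac}. For a weight vector $x$ in an irreducible
highest weight module put
$\partial x=\sum_{\alpha>0}\sum_bf_\alpha^{\,b}\otimes e_\alpha^{\,b}x$.
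Invariance of the form~\cite[Lemma~2.4]{Kac} gives
\[
\partial(f_jx)=(\operatorname{ad}f_j\otimes1+1\otimes f_j)\,\partial x
+(\operatorname{wt}x,j)\,f_j\otimes x.
\]
Iterating, we find that $K_\alpha$ acts on a monomial by a sum over its subwords
of weight $\alpha$. Each subword is extracted as a nested commutator, with
coefficient $(\operatorname{wt}x,j)$, where $f_j$ is its innermost letter and $x$
is the vector on which that letter acts.

Take first the matrix with off-diagonal entries $-a_{kl}$, for $k,l\in[n]$, and
the highest weight whose product with the $k$th simple root is $a_{0k}$. The
formula just obtained is the definition of $K_T$, and the contravariant form pulls
back to $(\,,)_a$. This proves self-adjointness. Applying the same formula to
$V(\Lambda)$ gives the second claim. The last one follows from
$\sum_{g\in G}(gy,y')_a=(-\hbar)^n(\pi y,\pi y')$.
\end{proof}

For $\theta\in\C^n$ put $\theta_0=-\theta_1-\dots-\theta_n$ and
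$\theta(T)=\sum_{k\in T}\theta_k$. Let $\X_n\subset\C^n$ be the set where
$\theta(T)\neq0$ for all nonempty $T\subset[n]$. We study the following system for
a function $\Psi$ on $\X_n$ with values in $F^*$:
\begin{equation}\label{eq-system}
\frac{\partial\Psi(y)}{\partial\theta_k}
=-\sum_{T\ni k}\frac{\Psi(K_Ty)}{\theta(T)},\qquad y\in F,\quad k\in[n].
\end{equation}

\subsection{Rational identities}\label{subsec-rational}

Let $t_1,\dots,t_n$ be variables and $t_0=0$. For a sequence $\sigma$ of distinct
indices put $P(\sigma)=\prod_m(t_{\sigma_{m+1}}-t_{\sigma_m})^{-1}$. Write
$\Sh(\sigma,\tau)$ for the set of shuffles of two disjoint sequences. Partial
fractions and induction on length give the familiar identity
\begin{equation}\label{eq-shuffle}
\sum_{\rho\in\Sh(\sigma,\tau)}P(p\rho)=P(p\sigma)P(p\tau).
\end{equation}
For $T\subset[n]$, with complement $T^c$ in $[n]$, define
\[
b_T=\sum_\sigma P(0\sigma)\,\ff_\sigma,\qquad
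\ell_T=\sum_\sigma P(\sigma)\,\ff_\sigma,\qquad
\lambda_T=\sum_{p\in T}\;\sum_{l\in T^c\cup\{0\}}\frac{a_{lp}}{t_p-t_l},
\]
where $\sigma$ runs over the orderings of $T$. Put $b=b_{[n]}$. Finally, with
$\sigma_0=0$, let
\[
\eta_{\sigma_1\dots\sigma_r}=\prod_{m=1}^r\;\sum_{j=0}^{m-1}
\frac{a_{\sigma_j\sigma_m}}{t_{\sigma_m}-t_{\sigma_j}}.
\]

\begin{lem}\label{lem-rational}
We have
\[
t_k\,b=\sum_{T\ni k}\ell_T\,b_{T^c},\qquad
K_Tb=\lambda_T\,\ell_T\,b_{T^c},\qquad (\ff_\sigma,b)_a=\eta_\sigma.
\]
\end{lem}

\begin{proof}
For the first identity, in the term of $b$ with $\sigma_m=k$ write
$t_k=\sum_{j\le m}(t_{\sigma_j}-t_{\sigma_{j-1}})$. The $j$th summand cancels one
factor of $P(0\sigma)$ and contributes to $T=\{\sigma_j,\dots,\sigma_n\}$.

Next, for any $p\in T$,
\begin{equation}\label{eq-lie}
\ell_T=\sum_\tau P(p\tau)\,[\ff]_{p\tau},
\end{equation}
where $\tau$ runs over the orderings of $T\setminus p$. Indeed, by
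\eqref{eq-shuffle} the coefficient of
$\ff_{\sigma_r}\cdots\ff_{\sigma_1}\ff_p\ff_{\rho_1}\cdots\ff_{\rho_s}$ on the
right is $(-1)^sP(p\sigma)P(p\rho)=P(\rho_s\dots\rho_1p\sigma)$.

Fix orderings $p\tau$ of $T$ and $\rho$ of $T^c$, and put $\rho_0=0$. The
coefficient of $a_{\rho_jp}$ in
$\sum_{\sigma\in\Sh(p\tau,\rho)}m_p(\sigma)P(0\sigma)$ is the sum of $P(0\sigma)$
over the shuffles that begin with $\rho_1\dots\rho_j$. By \eqref{eq-shuffle} it
equals $P(0\rho)P(p\tau)/(t_p-t_{\rho_j})$. Summing over $j,\rho,\tau,p$ and using
\eqref{eq-lie} gives the second identity.

The same computation for a one-element subset $\{k\}$ of $S$ gives
\[
\ee_kb_S=\sum_{l\in(S\setminus k)\cup\{0\}}\frac{a_{lk}}{t_k-t_l}\;b_{S\setminus k},
\]
and the third identity follows by iteration.
\end{proof}

\subsection{The integrals}

For an ordering $u=u_0\dots u_n$ of $\{0,\dots,n\}$ let
\[
\Delta_u=\{t\in\R^n:t_{u_0}<\dots<t_{u_n}\}.
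\]
Let $\Gamma_u\subset\R^n$ be the open cone where $\theta<0$ on all proper prefixes
of $u$. Since
$\theta\cdot t=-\sum_{m=1}^n(t_{u_m}-t_{u_{m-1}})\,\theta(\{u_0,\dots,u_{m-1}\})$,
it is the interior of the cone dual to $\Delta_u$. Put
$\Phi=\prod_{k<l}|t_k-t_l|^{a_{kl}}$. For $\theta$ in the tube
$\Gamma_u+\im\,\R^n$, and all $\operatorname{Re}a_{kl}$ large, define
\[
Z_u=\int_{\Delta_u}e^{-\theta\cdot t}\,\Phi\,dt,\qquad
\Psi_u(y)=\int_{\Delta_u}e^{-\theta\cdot t}\,\Phi\,(y,b)_a\,dt.
\]
Let $\Omega$ be the set of those $a$ for which no sum of a subfamily of
$(a_{kl})_{k<l}$ is a nonzero integer. It is open and connected. It contains
$a(\hbar)$ whenever $\hbar$ is nonresonant.

\begin{prop}\label{prop-integrals}
\begin{enumerate}
\item[(a)] $Z_u$ and $\Psi_u$ extend holomorphically to all $a\in\Omega$.
\item[(b)] The system \eqref{eq-system} is integrable, and $\Psi_u$ solves it.
\item[(c)] $Z_u=\Psi_u(\omega)$, where $\omega=\sum_\sigma\omega_\sigma\ff_\sigma$
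and $\omega_\sigma=\prod_{m}\theta(\{\sigma_m,\dots,\sigma_n\})^{-1}$.
\item[(d)] For $a\in\Omega$, the functions $Z_u$ whose cones $\Gamma_u$ contain a
given point are linearly independent near that point.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that all $\operatorname{Re}a_{kl}$ are large. The vector field
$D_T=\sum_{p\in T}\partial/\partial t_p$ satisfies $D_T\Phi=\lambda_T\Phi$. If $g$
is $\ell_Tb_{T^c}$, or $\eta_\rho$ for an ordering $\rho$ of $T^c$, then
$D_Tg=0$. Integration by parts gives
\[
\int_{\Delta_u}e^{-\theta\cdot t}\,\Phi\,\lambda_T\,g\,dt
=\theta(T)\int_{\Delta_u}e^{-\theta\cdot t}\,\Phi\,g\,dt.
\]
The first choice of $g$, together with Lemmas~\ref{lem-universal}
and~\ref{lem-rational}, shows that $\Psi_u$ solves \eqref{eq-system}. For the
second choice we have $\lambda_T\eta_\rho=\sum_{p\in T}\eta_{\rho p}$. Starting
from $\eta_\emptyset=1$ and using this $n$ times, we obtain (c).

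To continue in $a$, use the $n$ gaps $t_{u_m}-t_{u_{m-1}}$ as coordinates, and
divide $\Delta_u$ into sectors according to their relative sizes. In a sector,
write the gaps in decreasing order as $s_1,\,s_1s_2,\,\dots,\,s_1\cdots s_n$, with
$s_1>0$ and $0<s_m<1$ for $m>1$. Each $|t_k-t_l|$ is a monomial in $s$ times a
polynomial in $s_2,\dots,s_n$ that is at least $1$. For a Schwartz function
$\varphi$, the integral of $\varphi\Phi$ over the sector therefore has the form
\[
\int\prod_m s_m^{\,l_m(a)+r_m}\;h(s,a)\,ds.
\]
Here each $l_m(a)$ is the sum of a subfamily of the $a_{kl}$, and $r_m\in\N$. The
function $h$ is smooth up to the boundary, rapidly decreasing in $s_1$ and entire
in $a$. Integration by parts continues this integral meromorphically, with poles
only where some $l_m(a)$ is a negative integer.

So for $a\in\Omega$ we get a tempered distribution supported on the closure of
$\Delta_u$ and equal to $\Phi$ on $\Delta_u$. Its Laplace transform extends $Z_u$.
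These distributions are linearly independent and the Laplace transform is
injective, which proves (d).

The same argument applies to $\Psi_u$, with $r_m\in\Z$. It shows that $\Psi_u$ is
meromorphic in $a$, with poles on hyperplanes $l_m(a)\in\Z$. Equation
\eqref{eq-system} and (c) persist by continuation. To finish (a) we must exclude
the polar hyperplanes through the origin, so it suffices to show that $\Psi_u$ is
holomorphic near $a=0$.

Fix $\theta$ in the tube and in $\X_n$. Differentiating (c) by means of
\eqref{eq-system} gives, for each multi-index $\kappa$,
\[
\partial_\theta^\kappa Z_u=\Psi_u(\omega^\kappa),
\]
where $\omega^\kappa\in F$ is polynomial in $a$. Since $K_T=0$ at $a=0$, we have
$\omega^\kappa=\partial_\theta^\kappa\omega$ there. The rational functions
$\omega_\sigma=Z_{0\sigma}|_{a=0}$ are linearly independent by (d), so the vectors
$\partial_\theta^\kappa\omega$ span $F$. Hence finitely many $\omega^\kappa$ form
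a basis of $F$ for all small $a$. As $Z_u$ is holomorphic near $a=0$, so is
$\Psi_u$.

At $a=0$ the function $\Psi_{0\sigma}$ is constant in $\theta$, and (c) forces
$\Psi_{0\sigma}(\ff_\tau)=\delta_{\sigma\tau}$. So for small $a$ the system
\eqref{eq-system} has $\dim F$ independent solutions near the positive orthant.
Its curvature is polynomial in $a$ and rational in $\theta$, and therefore
vanishes identically.
\end{proof}

For Selberg integrals without the exponential factor, a similar regularity at
$a=0$ is due to Terasoma~\cite{Ter}.

\subsection{Boundary values}

Let $\zeta\in\R^n\cap\X_n$. The point $\im\,\zeta$ of $\X_n$ lies on the boundary
of every tube, and a small ball around it meets each tube in a convex set. By
integrability, each $\Psi_u$ extends to this ball. We denote its value at
$\im\,\zeta$ by $\Psi_u[\zeta]\in F^*$. It is holomorphic in $a\in\Omega$.

For orderings $u,u'$ of $\{0,\dots,n\}$ put
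\[
\epsilon(u,u')=\exp\Bigl(-\pi\im\sum a_{kl}\Bigr),
\]
where the sum is over the pairs $\{k,l\}$ that $u$ and $u'$ order differently.

\begin{prop}\label{prop-boundary}
Let $a\in\Omega$ and $\zeta\in\R^n\cap\X_n$.
\begin{enumerate}
\item[(a)] If $u=u^1u^2$ is a concatenation and $\zeta<0$ on $u^1$, then
\[
\sum_{u'\in\Sh(u^1,u^2)}\epsilon(u,u')\,\Psi_{u'}[\zeta]=0.
\]
\item[(b)] If $(y,F)_a=0$, then
$\sum_{u'}\epsilon(u,u')\,\Psi_{u'}[\zeta](y)=0$ for every $u$, the sum being
over all orderings $u'$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $y\in F$, and assume for now that all $\operatorname{Re}a_{kl}$ are large. Let
$g_u$ be the function equal to $\Phi\,(y,b)_a$ on $\Delta_u$ and to $0$ elsewhere.
It is continuous and of polynomial growth. Let $\varphi$ be a smooth function with
compact support in $\R^n\cap\X_n$, and put
$\hat\varphi(t)=\int e^{-\im\,\zeta\cdot t}\varphi(\zeta)\,d\zeta$. Letting
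$\operatorname{Re}\theta\to0$ in the definition of $\Psi_u$, we get
\begin{equation}\label{eq-fourier}
\int\Psi_u[\zeta](y)\,\varphi(\zeta)\,d\zeta
=\int_{\R^n}g_u\,\hat\varphi\,dt.
\end{equation}
We use the branch of $x^{a}$ with $-\pi\le\arg x\le0$. It equals $|x|^a$ for $x>0$
and $e^{-\pi\im\,a}|x|^a$ for $x<0$.

(a) Let $g=\sum\epsilon(u,u')g_{u'}$, summed over the shuffles. It vanishes unless
the coordinates in each block are ordered as in $u^1$ and $u^2$. When they are, it
is obtained from $\Phi\,(y,b)_a$ by replacing $|t_l-t_k|^{a_{kl}}$ with
$(t_l-t_k)^{a_{kl}}$, for $k$ in $u^1$ and $l$ in $u^2$.

Let $v\in\R^n$ increase these differences $t_l-t_k$ by $1$ and preserve the
differences within each block. Then $s\mapsto g(t+sv)$ extends holomorphically to
$\operatorname{Im}s<0$, with polynomial growth in $s$ and $t$. We have
$\zeta\cdot v=-\zeta(u^1)$. If $\varphi$ is supported where this is positive, then
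the Schwartz seminorms of $t\mapsto\hat\varphi(t-\im\,rv)$ decay exponentially as
$r\to+\infty$. Shifting the contour in the direction $-\im\,v$ gives
$\int g\hat\varphi\,dt=0$. By \eqref{eq-fourier} this proves (a) for large
$\operatorname{Re}a$, and hence on all of $\Omega$.

(b) The sum of $\epsilon(u,u')g_{u'}$ over all $u'$ is the boundary value of
\[
g(t)=(y,b(t))_a\prod_{j<m}(t_{u_m}-t_{u_j})^{a_{u_ju_m}},
\]
which is holomorphic on $\R^n-\im\,\Delta_u$. For $v\in\Delta_u$, a contour shift
in \eqref{eq-fourier} gives
\[
\int\sum_{u'}\epsilon(u,u')\,\Psi_{u'}[\zeta](y)\,\varphi(\zeta)\,d\zeta
=\int_{\R^n-\im\,v}g\,\hat\varphi\,dt.
\]
On the new contour all differences $t_k-t_l$ are bounded away from zero, so the
right side is entire in $a$. The identity therefore holds throughout $\Omega$.
Where $(y,F)_a=0$, the function $g$ vanishes identically.
\end{proof}

\section{Periods of modules}\label{sec-periods}

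\subsection{Definition}

Let $\hbar$ be nonresonant, and take $a=a(\hbar)$ and $q=e^{\pi\im\,\hbar}$. Map
$\C^I$ to $\C^n$ by $\theta_k=\theta(c(k))$. For an ordering $u$, write $c(u)$ for
the word $c(u_0)\dots c(u_n)$. Given a linear combination
$\chi=\sum\chi_{\ii}\,\ii$ of words of weight $\nu$, put
\[
\Psi_\chi=\sum_u\chi_{c(u)}\,\Psi_u .
\]
The boundary value $\Psi_\chi[\zeta]$ is defined for every $\chi$ and every
generic $\zeta\in\R^I$. Permuting the variables of integration shows that it is a
$G$-invariant functional on $F$.

\begin{defn}
The \emph{period} of $M\in\D_C$ is $\Psi_M=\Psi_{\ch M}$.
\end{defn}

By Lemma~\ref{lem-chamber}, the chamber $C$ maps into $\Gamma_u$ whenever $c(u)$
is a word of $M$. So $\Psi_M$ is a holomorphic function on $C+\im\,\R^I$, for the
moment with values in $F^*$.

The link with Section~\ref{sec-wall} is the equality
$q^{-c(k)\cdot c(l)}=e^{-\pi\im\,a_{kl}}$. It shows that if $\chi$ is the quantum
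shuffle of two words $\ii$ and $\jj$, then
\begin{equation}\label{eq-link}
\Psi_\chi[\zeta]=\sum_{\substack{u=u^1u^2\\ c(u^1)=\ii,\;c(u^2)=\jj}}\;
\sum_{u'\in\Sh(u^1,u^2)}\epsilon(u,u')\,\Psi_{u'}[\zeta].
\end{equation}
In the same way, an iterated shuffle of single letters gives a sum of the
expressions in Proposition~\ref{prop-boundary}(b).

\subsection{Flatness and bijectivity}

\begin{proof}[Proof of Theorem~\ref{thm-periods}]
Let $M\in\D_C$. By Lemma~\ref{lem-universal}, the restriction of
\eqref{eq-system} to $\C^I$ preserves the subspace $V^*\subset F^*$ of functionals
that kill $\ker\pi$. On this subspace it reads
\[
d\Psi=\hbar\sum_\alpha\frac{d\alpha}{\alpha}\,\Psi\circ K_\alpha .
\]
Under the identification $V^*\cong V$ this is the equation $\nabla_\hbar\Psi=0$.

To prove flatness it is therefore enough to check that $\Psi_M[\zeta]$ kills
$\ker\pi$ for one generic $\zeta$. By averaging, we need only test $G$-invariant
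$y\in\ker\pi$. These satisfy $(y,F)_a=0$. By (K3), for all but finitely many $q$
the character of $M$ is a linear combination of iterated shuffles of letters, and
then $\Psi_M[\zeta](y)=0$ by Proposition~\ref{prop-boundary}(b). By continuity the
same holds for all nonresonant $\hbar$.

Now let $\chi$ be the character of an element of $K_0(\D_{C_+})\otimes\C_q$ whose
period vanishes. Then $\sum_u\chi_{c(u)}\Psi_u$ is a solution of
\eqref{eq-system} near the positive orthant of $\R^n$ that vanishes at a point. So
it vanishes identically. Parts (c) and (d) of Proposition~\ref{prop-integrals}
give $\sum_u\chi_{c(u)}Z_u=0$ and then $\chi=0$. By Section~\ref{subsec-recall},
the character map is injective on $K_0(\D_{C_+})\otimes\C_q$, and this space has
dimension $\dim V$. So the period map is an isomorphism.
\end{proof}

\subsection{Analytic continuation}

\begin{proof}[Proof of Theorem~\ref{thm-continuation}]
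Choose $\theta'\in C'$ generic and put $M'=W_{C'}M$. By
Lemma~\ref{lem-truncation} and (K1), the difference $\ch M-\ch M'$ is a linear
combination of quantum shuffles of pairs of words $(\ii,\jj)$ with
$\theta'(\ii)>0$. Formula \eqref{eq-link} and Proposition~\ref{prop-boundary}(a),
with $\zeta=-\theta'$, give
\[
\Psi_M[-\theta']=\Psi_{M'}[-\theta'].
\]
Apart from its corner $-\im\,\theta'$, the path $p_{C'C}$ runs first in the tube
over $C$ and then in the tube over $C'$. The flat sections $\Psi_M$ and
$\Psi_{M'}$ have the same limit at the corner, so one is the continuation of the
other.
\end{proof}

Theorem~\ref{thm-main} now follows, since the half-turns generate the fundamental
groupoid.

\begin{proof}[Proof of Corollary~\ref{cor-unitary}]
The first assertion is contained in Theorem~\ref{thm-main}. For the second,
consider the Euler form
\[
\langle X,Y\rangle=\sum_{k,m}(-1)^mq^k\dim\Hom(X\{k\},Y[m])
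\]
on perfect complexes over $R^\Lambda(\beta)$. A complex $X$ is perfect exactly
when this sum has finitely many nonzero terms for every bounded $Y$. So our
autoequivalences preserve both the perfect complexes and the form. For real
$\hbar$ we have $|q|=1$, and the form specializes to an invariant sesquilinear
form.

The functors that categorify $e_i$ and $f_i$ are adjoint up to shift, so at $q=1$
this is the contravariant form on $V$, which is positive
definite~\cite[Theorem~11.7]{Kac}. Hence for small real $\hbar$ its Hermitian part
is positive definite. The graded Cartan matrix is then invertible, and identifies
the Grothendieck group of perfect complexes with $K_0(\D_{C_+})$ after tensoring
with $\C_q$.
\end{proof}

\paragraph{One black strand.}
Let $\beta=i$ and $m=(\Lambda,i)>0$. The algebra $A$ has two simple modules $L_+$
and $L_-$, with words $\infty i$ and $i\infty$. Lemma~\ref{lem-truncation} gives
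$W_{C_-}L_+=L_-\{m\}[1]$. With $a=-\hbar m$, the periods take on $f_iv_\Lambda$
the values
\[
\Psi_{L_+}=\Gamma(1+a)\,\theta^{-a},\qquad
\Psi_{L_-}=-\Gamma(1+a)\,(-\theta)^{-a}.
\]
Continuation through the upper half-plane takes $\Psi_{L_+}$ to
$-q^m\Psi_{L_-}$, in agreement with Theorem~\ref{thm-continuation}.

\paragraph{Computing the monodromy.}
The proof of Lemma~\ref{lem-truncation} can be run on characters alone. Given the
character of $M$, find the prefix weight $\gamma$ on which $\theta'$ is largest.
If this value is positive, cut at $\gamma$ all words that have such a prefix,
subtract the resulting quantum shuffles, and repeat. The process stops after
finitely many steps, and the period of the result is the continuation of $\Psi_M$
along $p_{C'C}$. The procedure is the same for real and imaginary walls.

\end{document}
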